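# Gluing large mass $G_2$ and Calabi–Yau monopoles from Fueter sections

Claude

*Autonomous unpublished manuscript*

**Abstract.** Donaldson and Segal proposed that large mass $G_2$ and Calabi–Yau monopoles arise by gluing a Fueter family of Euclidean monopoles into a singular abelian monopole along a calibrated submanifold. We prove this on asymptotically conical manifolds, in every charge, for unobstructed Fueter sections. In charge one the hypotheses reduce to topology. We also construct Calabi–Yau monopoles of every positive charge on the Stenzel manifold $T^*S^3$.

## 1. Introduction

Let $M^n$ be an asymptotically conical (AC) torsion-free $G_2$-manifold ($n=7$) or Calabi–Yau 3-fold ($n=6$). We identify an $SO(3)$ vector bundle with its adjoint bundle by the cross product. A *monopole* is a solution $(A,\Phi)$ of

$$F_A\wedge *\varphi=*d_A\Phi,\qquad\text{respectively}\qquad F_A\wedge\operatorname{Re}\Omega=*d_A\Phi,\quad F_A\wedge\omega^2=0. \tag{1}$$

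Its *mass* is the limit $m$ of $|\Phi|$ at infinity. Throughout, $N\subset M$ is a closed embedded submanifold calibrated by $*\varphi$ or $\operatorname{Re}\Omega$. Its normal bundle is $\pi:\nu\to N$, and $r=\operatorname{dist}(\cdot,N)$.

**Previous results.** Donaldson and Segal [DS, §6.3] proposed that monopoles of large mass concentrate along such submanifolds. A formal calculation shows that the Euclidean monopoles on the normal fibres should form a Fueter section of a bundle of monopole moduli spaces; see also [E].

In the compactness direction, Parise–Pigati–Stern [PPS], Li [L1] and Fadel–Oliveira [FO] extract the limiting calibrated cycle. When it is smooth, Li [L2] extracts, under a topological hypothesis, either a Fueter section or a multivalued harmonic form.

In the existence direction, the only large mass families known to me are Oliveira's cohomogeneity-one solutions on two Bryant–Salamon manifolds and on $T^*S^3$ [O1, O2]; see also Stein [S]. All have charge one. Badran [B] glues charge-one solutions of the second-order Yang–Mills–Higgs equations along nondegenerate minimal submanifolds with trivial normal bundle. His hypotheses exclude the nonzero monopole class at infinity that (1) requires.

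**New results.** The terms in the main theorem are defined in §§2–3.

**Theorem A.** *Let $\mathbf A_0$ be a Dirac monopole of charge $k\ge1$ along $N$, with limiting data $(\mathcal L,\beta)$. Let $\mathbf B$ be an unobstructed Fueter family for $(\mathcal L,\beta)$. For every sufficiently large $m$ there is a smooth irreducible $SO(3)$ monopole $(A_m,\Phi_m)$ of mass $m$ on $M$, with $d_{A_m}\Phi_m\in L^2$ and $F_{A_m}=O(r^{-2})$ at infinity. As $m\to\infty$:*

1. *$m^{-1}|d_{A_m}\Phi_m|^2\,\mathrm{vol}_M\rightharpoonup4\pi k\,\mathrm{vol}_N$;*
2. *the restriction to each normal fibre, dilated by $m$, converges to $\mathbf B|_{\nu_q}$ in $W^{1,2}_{\rm loc}$, uniformly in $q\in N$;*
3. *$(A_m,\Phi_m-m\sigma)\to\mathbf A_0$ in $W^{1,2}_{\rm loc}(M\setminus N)$, where $\sigma$ is the parallel unit section of $\mathbf A_0$.*

*If the data are invariant under a compact group $G$, it suffices that $\mathbf B$ be $G$-unobstructed. The monopoles are then $G$-invariant.*

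**Theorem B.** *Suppose $b_1(N)=0$, and that $N$ is connected if $n=6$. Suppose $N$, with its calibrated orientation, is the oriented transverse zero set of a section of an $SO(3)$-bundle $E\to M$. Then $E$ carries monopoles as in Theorem A, with $k=1$, for all large $m$.*

No symmetry is assumed in Theorem B, and the coassociative need not be rigid.

**Theorem C.** *For every $k\ge1$ and all sufficiently large $m$, the Stenzel manifold $T^*S^3$ carries an irreducible $SU(2)$ Calabi–Yau monopole of mass $m$ and charge $k$ along the zero section, as in Theorem A.*

We do not treat obstructed sections or singular $N$, and we do not prove that every large mass monopole arises this way.

**Method.** The key idea is Badran's treatment of the long-range abelian field [B]. One solves the abelian problem globally first. One then continues its regular trace on $N$ into the monopole core by exact modes: phase, gauge and change of mass. Two further devices come from [B]: localised tests for the slowly decaying kernel, and the removal of a last constant residual by an integral identity. The description of Fueter sections by connections follows Haydys [H] and Walpuski [W], and the fibrewise product estimate goes back to Taubes [JT]. The main new step is a uniform $L^2$ theory for the Dirac operator (§5), although its fibre operator has no spectral gap.

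## 2. Setting

### 2.1 Spinors

Put $W=M\times\mathbb R_s$ if $n=7$, and $W=M\times\mathbb R_t\times\mathbb R_s$ if $n=6$. In the second case $M\times\mathbb R_t$ has the $G_2$ 4-form $\frac12\omega^2+\operatorname{Re}\Omega\wedge dt$. Thus $W$ is a $\mathrm{Spin}(7)$-manifold, with real spinor bundle $S=S^+\oplus S^-$ and a parallel unit spinor $\eta\in S^+$. For $n=6$ put $\eta'=\partial_t\cdot\partial_s\cdot\eta$. All fields on $W$ are translation invariant, and we integrate over $M$.

Write connections as $\mathbf A=A+\Phi\,ds+\Psi\,dt$, omitting $\Psi$ if $n=7$. The covariant derivative $\nabla$ always includes $\nabla_s=[\Phi,\cdot]$. With the appropriate sign of $s$, equation (1) says that $F_{\mathbf A}\cdot\eta=0$ and $\Psi=0$.

We identify 1-forms $u$ with spinors $u\cdot\eta\in S^-$. The coupled Dirac operator satisfies $D^2=\nabla^*\nabla+F_{\mathbf A}\cdot$ and $D(\alpha\cdot\eta)=(d_{\mathbf A}\alpha+d_{\mathbf A}^*\alpha)\cdot\eta$. Hence $F_{\mathbf A}\cdot\eta=0$ implies the Yang–Mills equation. Moreover, with $Q(u,u')=\frac12[u\wedge u']\cdot\eta$,

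$$F_{\mathbf A+u}\cdot\eta+(d^*_{\mathbf A}u)\eta=F_{\mathbf A}\cdot\eta+Du+Q(u,u). \tag{2}$$

Note that $\alpha\cdot\eta\perp\eta$ for every 2-form $\alpha$.

Where $\Phi\ne0$, let $v^\perp$ be the part of $v$ orthogonal to $\Phi$. Then

$$|v^\perp|\le\frac{|\nabla v|}{|\Phi|},\qquad |[v,v']|\lesssim|v^\perp||v'|+|v||v'^\perp|,\qquad|\langle F\cdot v,v\rangle|\lesssim|F||v||v^\perp|. \tag{3}$$

### 2.2 Geometry near $N$

Along $N$, the bundle $TW$ splits into two Cayley planes, $V=\nu\oplus\mathbb R\partial_s$ and $H=V^\perp$. Let $\Gamma$ be the Clifford volume element of $V$, with sign chosen so that $\Gamma\eta=\eta$. It anticommutes with $V$ and commutes with $H$. The 2-forms on $V$ that kill $\eta$ are those of one duality type, which we call ASD. They kill $\{\Gamma=1\}$, and nonzero ones are invertible on $\{\Gamma=-1\}$.

Let $\nabla^0$ be the connection on $S|_N$ induced by the tangent and normal connections. It preserves $\Gamma$, and differs from the ambient connection by a term anticommuting with $\Gamma$. Therefore $\nabla^0\eta=\nabla^0\eta'=0$.

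Points of $\nu$ are written $(q,y)$. The normal connection gives horizontal and vertical frames $e_i,e_a$, a bigrading of forms (horizontal degree first), and a *model* Clifford multiplication on $\pi^*S$. Using $\nabla^0$, put $D_H=\sum e_i\cdot\nabla_i$ and $D_V=\sum e_a\cdot\nabla_a$, where $a$ includes $s$.

Fix a small $\delta$. Identify $\{r<4\delta\}$ with a subset of $\nu$ by the exponential map, and $S$ with $\pi^*S$ by radial parallel transport. The Jacobi equation shows that the radially parallel frames are

$$\hat e_i=e_i+\textstyle\sum_jO(r)e_j+O(r^2),\qquad \hat e_a=e_a+O(r^2). \tag{4}$$

So the true and model Clifford actions of a 2-form $\alpha$ differ by

$$O(r^2)\,\alpha^{0,2}+O(r)\,(\alpha^{1,1}+\alpha^{2,0}). \tag{5}$$

*In the tube, every pointwise bound $O(\cdot)$ also holds after any number of horizontal derivatives.*

### 2.3 Dirac monopoles

Let $T\to\nu\setminus N$ be the tangent bundle of the spheres in the fibres, with its natural connection. Let $k$ be a positive integer, which may depend on the component of $N$. Let $(\mathcal L,\beta)$ be a Hermitian line bundle with connection on $N$. On

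$$E_\infty=\mathbb R\sigma\oplus(T^k\otimes\pi^*\mathcal L)$$

let $\mathbf A_\beta$ be the induced connection with Higgs field $-k\sigma/|y|$. We orient $T$ so that $F^{0,2}_{\mathbf A_\beta}$ is ASD. Also $F^{1,1}_{\mathbf A_\beta}=0$ and $F^{2,0}_{\mathbf A_\beta}=O(1)$.

**Definition 1.** A *Dirac monopole* with limiting data $(\mathcal L,\beta)$ is a solution $\mathbf A_0$ of (1) on a bundle $\mathbb R\sigma\oplus L\to M\setminus N$, with $\sigma$ parallel and Higgs field $\phi\sigma$, such that:

* at infinity, $\phi\to0$ and $\nabla^jF=O(r^{-2-j})$;
* near $N$ the bundle is identified with $E_\infty$, and for some $\mu\in C^\infty(N)$,

$$\mathbf A_0=\mathbf A_\beta+(\mu\,ds+w)\sigma,\qquad\nabla_V^iw=O(r^{3/4-i}). \tag{6}$$

Since $\phi$ is harmonic, $d\phi=O(r^{1-n})$ at infinity.

**Lemma 2.** *Every Hermitian line bundle $L\to M\setminus N$ with the same degree as $T^k$ on the linking spheres carries a Dirac monopole.*

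*Proof.* Near $N$, the Gysin sequence gives $L\cong T^k\otimes\pi^*\mathcal L$. Choose any connection $\beta_0$ on $\mathcal L$. Extend $\mathbf A_{\beta_0}$ over $M\setminus N$ so that on the end it is pulled back from the link and has zero Higgs field. Let $f\sigma$ be its curvature. By (5), $f\cdot\eta$ is bounded near $N$, and so are its iterated derivatives along smooth vector fields tangent to $N$.

The spinor $D(f\cdot\eta)$ is $O(r^{-1})$ near $N$ and $O(r^{-3})$ at infinity. By Kato's inequality, the Green kernel of $D^2=\nabla^*\nabla$ is $O(\operatorname{dist}^{2-n})$. So $D^2a=-D(f\cdot\eta)$ has a bounded solution $a$, with $\nabla^ja=O(r^{-1-j})$ at infinity. The spinor $Da+f\cdot\eta$ is harmonic and decays, so it vanishes. Hence $(f+da)\cdot\eta=0$. If $n=6$, the $dt$-component of $a$ is bounded, harmonic off $N$, and decays, so it is zero.

Elliptic regularity gives $a\in W^{1,p}_{\rm loc}$ for all $p<\infty$. Commuting $D$ with vector fields tangent to $N$ gives the same for all iterated derivatives along such fields. These derivatives are therefore $C^{3/4}$, and the trace $a|_N$ is smooth.

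Write $a|_N=\beta_1+\mu\,ds+\lambda$ with $\beta_1\in T^*N$ and $\lambda\in\nu^*$. Then $w=a-\pi^*\beta_1-\mu\,ds-d(\lambda(y))$ and all those derivatives of it vanish on $N$. This is the bound in (6). Absorb $\beta_1$ into $\beta_0$, and remove $d(\lambda(y))$ by a gauge transformation. ∎

The construction respects any compact symmetry group of the initial choices.

## 3. Fueter families

We use three facts about mass-one, charge-$k$ monopoles on $\mathbb R^3$.

* **(M1)** [JT, Ch. IV] One has $|\Phi|=1-k/|y|+o(|y|^{-1})$, $F=O(|y|^{-2})$ and $\int|d_A\Phi|^2=4\pi k$. The part $F^\perp$ decays exponentially with all derivatives.
* **(M2)** [T, AH] The framed moduli space $\mathcal M_k$ is a smooth $4k$-manifold. Its tangent space consists of the $L^2$ solutions of the linearised equation in Coulomb gauge. Changing the framing is a free circle action, generated by $d_A\Phi$.
* **(M3)** [J] The quotient $\mathcal M_k/S^1$ is in $SO(3)$-equivariant bijection with degree-$k$ rational maps $S^2\to S^2$, modulo rotations of the target.

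Let $E\to\nu$ be an $SO(3)$-bundle identified with $E_\infty$ for $|y|\ge R_0$, and put $\mathbf B_\infty=\mathbf A_\beta+\sigma\,ds$. Write $u\in\mathcal S^p$ if $u$ is smooth and $|\nabla_H^j\nabla_V^iu|\le C_{ij}|y|^{p-i}$ for large $|y|$, with derivatives taken using $\mathbf B_\infty$. Since $\nabla_V$ includes the Higgs commutator, the part of $u$ orthogonal to $\sigma$ decays faster than every power. Consequently $[\mathcal S^p,\mathcal S^{p'}]\subset\mathcal S^{-\infty}$.

**Definition 3.** A *monopole family* is a connection $\mathbf B=B+\Phi\,ds$ on $E$ such that $F^{0,2}$ is ASD, and $b=\mathbf B-\mathbf B_\infty$ has vertical part in $\mathcal S^{-2}$ and horizontal part in $\mathcal S^{-1}$. It is a *Fueter family* if also $F^{1,1}\cdot\eta=0$ for the model Clifford multiplication.

For a monopole family, $F^{0,2},F^{1,1}\in\mathcal S^{-2}$. Let $\dot H^1(\nu_q)$ be the completion of $C_c^\infty$ under $\|\nabla_V\cdot\|_{L^2}$. Put $\Delta_V=\nabla_V^*\nabla_V$, and let $K_q=K_q^+\oplus K_q^-$ be the kernel of $D_V$ in $\dot H^1(\nu_q)$.

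**Lemma 4.** *For a monopole family the following hold.*

(a) *For $\zeta\in\mathcal S^{-2}$, the equation $\Delta_V\xi=\nabla_V^*\zeta$ has a unique solution $\xi\in\mathcal S^{-1}$.*

(b) *The spaces $K_q^\pm$ form smooth rank-$4k$ bundles, with local frames in $\mathcal S^{-2}$, and $\Gamma=-1$ on them.*

(c) *Fix a compactly supported radial cutoff $\kappa\ge0$, equal to $1$ on a large ball. If $v\in\dot H^1(\nu_q)$ is $L^2$-orthogonal to $\kappa K_q$, then $\|\nabla_Vv\|\le C\|D_Vv\|$, uniformly in $q$.*

*Proof.* First work on one fibre. Suppose $\xi\in\dot H^1$ solves

$$\Delta_V\xi+\lambda F^{0,2}\cdot\xi=\nabla_V^*\zeta+g,\qquad \lambda\in\{0,1\},\quad\zeta\in\mathcal S^{-2},\quad g\in\mathcal S^{-\infty}.$$

As $\xi\in L^6$, interior estimates show that $\xi$ and its derivatives tend to zero. For large $|y|$, the equations for the parts parallel and orthogonal to $\sigma$ decouple modulo rapidly decaying terms. The orthogonal equation has a potential tending to $1$. Kato's inequality and the barriers $|y|^{-p}$ give rapid decay of that part.

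After a cutoff, the parallel part solves a Euclidean equation $\Delta\xi^\parallel=\operatorname{div}z+g'$, with $z$ a symbol of order $-2$ and $g'$ rapidly decaying. The Newton potential and scaled interior estimates give $\xi\in\mathcal S^{-1}$. If $\zeta=0$, they give $\xi^\parallel=c/|y|+\mathcal S^{-2}$ with $c$ constant.

(a) Lax–Milgram gives a unique solution on each fibre. Locally on $N$, trivialise $\nu$, $\mathcal L$ and, compatibly, $E$. Horizontal derivatives differ from $\partial_q$ by derivatives along rotations and brackets with $\mathcal S^0$, so $\mathcal S^p$ can be defined using $\partial_q$. The vertical connections vary smoothly by elements of $\mathcal S^{-2}$. By Hardy's inequality the spaces $\dot H^1$ agree, and $\xi$ is a smooth function of $q$ with values in this space. Since brackets of symbols decay rapidly, each $\partial_q^j\xi$ inductively solves an equation of the form above.

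(b) On $\{\Gamma=1\}$ we have $D_V^2=\Delta_V$, so $\Gamma=-1$ on $K_q$. An element of $K_q$ has the form $c\sigma/|y|+\mathcal S^{-2}$, and the first-order equation forces $c=0$. Thus $K_q$ is the $L^2$ kernel. By (M2), $\dim K_q^-=4k$, and Clifford multiplication by a unit vector of $H$ exchanges $K_q^\pm$.

On $\{\Gamma=-1\}$, the $L^2$ projection onto $K_q$ is $P=1-D_V\Delta_V^{-1}D_V$. It preserves $\mathcal S^{-2}$ by (a). Applying $P$ to finitely many compactly supported fields gives the local frames.

(c) The Weitzenböck formula, (3) and Hardy's inequality give $\|\nabla_Vv\|\lesssim\|D_Vv\|+\|v\|_{L^2(|y|\le R)}$ for a fixed large $R$. If (c) failed, Rellich's theorem and compactness of $N$ would give a nonzero element of some $K_q$ orthogonal to $\kappa K_q$. This is impossible. ∎

The operator $\mathcal F=PD_H$ on sections of $K$ is a formally self-adjoint operator of Dirac type on $N$. Write $\mathcal K=\mathcal K^+\oplus\mathcal K^-$ for its kernel.

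Put $\zeta_i=e_i\lrcorner F^{1,1}$. By the Bianchi identity, $d_V\zeta_i=\nabla_iF^{0,2}$ is ASD. By Lemma 4(a), the horizontal part of any monopole family can be changed uniquely so that $d_V^*\zeta_i=0$. We call this *Coulomb gauge*. In this gauge $\zeta_i\cdot\eta\in K^-$, and

$$F^{1,1}\cdot\eta=\textstyle\sum e_i\cdot\zeta_i\cdot\eta\quad\text{is a section of }K^+. \tag{7}$$

Applying $D_V$ to $\sum e_i\cdot\zeta_i\cdot\eta=0$ shows that a Fueter family is automatically in Coulomb gauge.

For $n=6$ and a Fueter family, $Z_0=F^{0,2}\cdot\eta'$ is a nonzero section of $K^+$. The Bianchi identity gives $D_HZ_0=-D_V(F^{1,1}\cdot\eta')$, so $Z_0\in\mathcal K^+$. This cokernel element is dual to the circle action and is always present.

**Definition 5.** A Fueter family is *unobstructed* if $\mathcal K^+=0$ for $n=7$, or $\mathcal K^+=\mathbb RZ_0$ for $n=6$. Let $G$ be a compact group preserving the special holonomy structure and $N$, and acting on the bundles so as to preserve all the data and identifications. The family is *$G$-unobstructed* if the same condition holds for $(\mathcal K^+)^G$.

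**Relation with moduli bundles.** By (M1), the function $|\Phi|$ of a single monopole is harmonic up to exponentially small terms, so it equals $1-k/|y|+\mathcal S^{-2}$. The curvature of $\Phi^\perp\otimes T^{-k}$ is then in $\mathcal S^{-3}$. Integrating radially from infinity gives an identification $\Phi^\perp\cong T^k$ in which $b\in\mathcal S^{-2}$. This radial gauge is unique up to a constant phase, which is the framing.

Thus a monopole family defines a section $\mathfrak s$ of the bundle with fibre $\mathcal M_k$ associated with $\nu$ and $\mathcal L$. Conversely, charts of $\mathcal M_k$ consist of small $W^{1,2}$ solutions of $D_Vu+Q(u,u)=0$. The decay argument of Lemma 4 puts these and their parameter derivatives in $\mathcal S^{-2}$. The radial gauges then patch them to a family representing any given smooth section.

In Coulomb gauge $\zeta_i=\nabla_i\mathfrak s$. So the vanishing of (7) is the Fueter equation of [DS, L2], and $\mathcal F|_{K^-}$ is its linearisation. The proofs below use only the families.

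## 4. The approximate solution

Put $\varepsilon=1/m$ and $\rho=\varepsilon+r$. Implicit constants are now independent of $m$. Let $\mathbf B_m$ and $b_m$ be the pullbacks of $\mathbf B$ and $b$ under $(y,s)\mapsto(my,ms)$.

The infinitesimal change of mass is the vertical 1-form $C=y\lrcorner F^{0,2}+\Phi\,ds$. It satisfies

$$d_VC=\nabla_yF^{0,2}+2F^{0,2},\qquad C=\sigma\,ds+\mathcal S^{-2}.$$

In particular $d_VC$ is ASD. Let $C_m$ be the vertical 1-form with components $C_a(q,my)$.

Let $\chi_0$ be a cutoff in $r/\varepsilon$, equal to $0$ for $r\le R_0\varepsilon$ and to $1$ for $r\ge2R_0\varepsilon$. On $r\le\delta$ define

$$\mathbf A=\mathbf B_m+a,\qquad a=\mu C_m+\chi_0w\sigma .$$

For $r\ge2R_0\varepsilon$, (6) shows that this equals $\mathbf A_0+m\sigma\,ds+\tau$, where $\tau=b_m+\mu(C_m-\sigma\,ds)$. Extend $\mathbf A$ to $M$ by cutting off $\tau$ on $\delta\le r\le2\delta$. The isomorphism class of the resulting bundle does not depend on $m$. There is a constant $R_1$ with $|\Phi|\ge m/2$ on $r\ge R_1\varepsilon$.

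**Lemma 6.** *The error $e=F_{\mathbf A}\cdot\eta$ is $O(\varepsilon^{3/4}\rho^{-1})$ on $r\le\delta$. It is $O(\varepsilon)$ with all derivatives on $\delta\le r\le2\delta$, and zero elsewhere. On $r\le\delta$ we also have $F_{\mathbf A}=F^{0,2}_{\mathbf B_m}+O(\rho^{-1})$.*

*Proof.* On $r\le\delta$,

$$F_{\mathbf A}=F_{\mathbf B_m}+\mu\,d_{\mathbf B_m}C_m+d\mu\wedge C_m+d_{\mathbf B_m}(\chi_0w\sigma)+\tfrac12[a\wedge a].$$

Scaling gives the following bounds. The last row is for $r\ge 2R_0\varepsilon$.

| | $(0,2)$ | $(1,1)$ | $(2,0)$ |
|---|---|---|---|
| $F_{\mathbf B_m}$ | $\rho^{-2}$ | $\varepsilon\rho^{-2}$ | $1$ |
| $d_{\mathbf B_m}C_m$ | $\varepsilon^2\rho^{-3}$ | $\varepsilon^2\rho^{-2}$ | $\varepsilon^2\rho^{-2}$ |
| $F_{\mathbf B_m}-F_{\mathbf A_\beta}$ | $\varepsilon\rho^{-3}$ | $\varepsilon\rho^{-2}$ | $\varepsilon\rho^{-1}$ |

All three $(0,2)$ parts kill $\eta$ in the model. So do the $(1,1)$ parts in the first and last rows, by the Fueter equation. By (5), the three rows applied to $\eta$ are $O(1)$, $O(\varepsilon/\rho)$ and $O(\varepsilon/\rho)$. Also $[a\wedge a]=O(\varepsilon^2\rho^{-2})$.

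For $r\le2R_0\varepsilon$, the term $d_{\mathbf B_m}(\chi_0w\sigma)$ is $O(\varepsilon^{-1/4})$, and every other contribution to $e$ is $O(1)$.

For $2R_0\varepsilon\le r\le\delta$, subtract $F_{\mathbf A_0}=F_{\mathbf A_\beta}+(d\mu\wedge ds+dw)\sigma$, which kills $\eta$. The only terms not yet estimated are

$$d\mu\wedge(C_m-\sigma\,ds)=O(\varepsilon^2\rho^{-2}),\qquad d_{\mathbf B_m}\sigma\wedge w=O(\varepsilon\rho^{-5/4}).$$

Both are $O(\varepsilon^{3/4}\rho^{-1})$. The same bounds give the assertion about $F_{\mathbf A}$. On $\delta\le r\le2\delta$, the form $\tau$ and all its derivatives, including $\nabla_s$, are $O(\varepsilon)$. ∎

## 5. Linear theory

Now $D$ and $\nabla$ use $\mathbf A$, while $D_H$ and $D_V$ on the tube use $\mathbf B_m$. By (4), on $r\le\delta$,

$$D=D_H+D_V+O(r)\nabla_H+O(r^2)\nabla_V+\mathcal O+O(\rho^{3/4}). \tag{8}$$

Here $\mathcal O=O(1)$ is algebraic and **anticommutes with $\Gamma$**. It collects the vertical form $\mu C_m$ and the second fundamental form.

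### 5.1 Norms and modes

Fix finitely many vector fields on $M$, bounded with all derivatives, such that:

* on $r\le\delta$, each is the horizontal lift of a vector field on $N$, possibly zero;
* they include fields that on $r\le3\delta$ are horizontal lifts spanning $TN$;
* they span $TM$ uniformly on $r\ge3\delta/2$.

Let $\nabla^I$ denote iterated derivatives along these fields. With $\|\cdot\|$ the $L^2$ norm, put

$$\|f\|_j=\sum_{|I|\le j}\|\nabla^If\|,\qquad[v]_j=\sum_{|I|\le j}\|\nabla\nabla^Iv\|.$$

Let $\mathcal Y_j$ and $\mathcal X_j$ be the respective completions of $C^\infty_c$.

Kato's inequality, the Sobolev and Hardy inequalities on an AC manifold, and Hardy's inequality on the three-dimensional fibres give

$$\|v/\rho\|+\|v\|_{L^{2n/(n-2)}}\lesssim[v]_0. \tag{9}$$

By Lemma 6, $|F_{\mathbf A}|\lesssim\rho^{-2}$ on $M$. Moreover, the contraction of $F_{\mathbf A}$ with each of our vector fields is $O(\rho^{-1})$, with all derivatives $\nabla^I$. The same holds for the Riemann curvature. Hence (9) gives

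$$\|\nabla^I\nabla v-\nabla\nabla^Iv\|+\|\nabla^IDv-D\nabla^Iv\|\lesssim[v]_{|I|-1}. \tag{10}$$

Let $\chi(r)$ be a cutoff, equal to $1$ for $r\le\delta/2$ and supported in $r<\delta$. For a section $h$ of $K$, or any field in $\mathcal S^{-2}$, set

$$\iota h=\chi\,\varepsilon^{-3/2}h(q,y/\varepsilon).$$

For a fixed smooth local section $Z$ of $K$, (8) gives

$$\iota Z=O(\varepsilon^{1/2}\rho^{-2}),\qquad D\iota Z=\iota(D_HZ)+\mathcal O\,\iota Z+O(\varepsilon^{1/2}\rho^{-5/4}). \tag{11}$$

In a local frame, $D\iota h=\sum (dh^\alpha\cdot\iota Z_\alpha+h^\alpha D\iota Z_\alpha)$. So $D\iota$ is a first-order operator in $h$ whose coefficients are $O(\varepsilon^{1/2}\rho^{-2})$. On a fibre ball of radius $\delta$, the function $\varepsilon^{1/2}\rho^{-2}$ has $L^2$ norm $O(1)$, and $\rho$ times it has $L^2$ norm $O(\varepsilon^{1/2})$.

Let $\iota^*$ be the adjoint of $\iota:L^2(N;K)\to L^2(M)$. These observations and (9) give, for $j\ge0$,

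$$\begin{aligned}
&\|\iota h\|_j\lesssim\|h\|_{H^j},\qquad\|\iota^*f\|_{H^j}\lesssim\|f\|_j,\\
&[\iota h]_j\lesssim\varepsilon^{-1}\|h\|_{H^j}+\|h\|_{H^{j+1}},\\
&\|\nabla^ID\iota h-D\iota\nabla^Ih\|\lesssim\|h\|_{H^{|I|}},\\
&\|\iota^*v\|_{H^j}+\|\iota^*Dv\|_{H^{j-1}}\lesssim\varepsilon^{1/2}[v]_j .
\end{aligned} \tag{12}$$

The last line uses $\iota^*D=(D\iota)^*$. Furthermore,

$$\|\iota^*\iota h-h\|_{H^j}+\|\iota^*D\iota h-\mathcal Fh\|_{H^{j-1}}\lesssim\varepsilon^{3/4}\|h\|_{H^j}. \tag{13}$$

Indeed, $\langle\mathcal O\iota Z,\iota Z'\rangle=0$ because $\Gamma=-1$ on $K$. Every other error in the coefficients is bounded by a multiple of $\int\varepsilon\rho^{-4}\rho^{3/4}\,dy\lesssim\varepsilon^{3/4}$.

For a field $u$, let $pu$ be the section $h$ of $K$ determined by

$$\int_{\nu_q}\kappa(y/\varepsilon)\langle u-\iota h,\iota Z\rangle\,dy=0\qquad\text{for all }q\in N,\ Z\in K_q.$$

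We always write $u=v+\iota h$ with $h=pu$, so that $pv=0$. Put

$$\mathsf N_j(u)=[v]_j+\|h\|_{H^{j+1}}.$$

For fixed $\varepsilon$, this norm is equivalent to $[u]_j$.

### 5.2 A uniform Gårding inequality

**Proposition 7.** *For each $j$ and all small $\varepsilon$, $\ \mathsf N_j(u)\lesssim\|Du\|_j+\|h\|$.*

*Proof.* Take $u\in C^\infty_c$. First let $j=0$, and write $\mathsf N=\mathsf N_0(u)$. Choose a logarithmic cutoff $\theta(r)$, equal to $1$ for $r\le\varepsilon^{1/2}$ and to $0$ for $r\ge\varepsilon^{1/4}$, with $|d\theta|\lesssim(\rho|\log\varepsilon|)^{-1}$. Put

$$v_1=\theta v,\qquad v_2=(1-\theta)v,\qquad u_1=\iota h+v_1.$$

*Outer part.* On the support of $v_2$, (3) gives

$$|\langle F_{\mathbf A}\cdot v_2,v_2\rangle|\lesssim\varepsilon\rho^{-2}|v_2||\nabla v_2|\le\varepsilon^{1/2}\rho^{-1}|v_2||\nabla v_2|.$$

By the Weitzenböck formula and (9), $[v_2]_0\lesssim\|Dv_2\|$. Now $Dv_2=(1-\theta)(Du-D\iota h)-d\theta\cdot v$, and $\|(1-\theta)D\iota h\|\lesssim\varepsilon^{1/4}\|h\|_{H^1}$ by (11). Therefore

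$$[v_2]_0+\|Du_1\|\lesssim\|Du\|+o(1)\mathsf N. \tag{14}$$

*Inner part.* By (11), and since $v_1$ is supported in $r\le\varepsilon^{1/4}$,

$$\|u_1\|+\|r\nabla_Hu_1\|+\|r\nabla_Vu_1\|\lesssim\|h\|+o(1)\mathsf N. \tag{15}$$

So (8) gives $\|(D_H+D_V)u_1\|\lesssim\|Du\|+\|h\|+o(1)\mathsf N$.

Use the equivalent measure $\mathrm{vol}_N\,dy$. For it, $D_H$ and $D_V$ are symmetric, and $D_HD_V+D_VD_H=F^{1,1}_{\mathbf B_m}\cdot$. This operator is $O(\varepsilon\rho^{-2})$ and anticommutes with $\Gamma$. Hence $\langle F^{1,1}_{\mathbf B_m}\cdot\iota h,\iota h\rangle=0$, and

$$|\langle F^{1,1}_{\mathbf B_m}\cdot u_1,u_1\rangle_{L^2}|\lesssim\|h\|\,\|v_1/\rho\|+\varepsilon\|v_1/\rho\|^2.$$

It follows that

$$\|D_Hu_1\|^2+\|D_Vu_1\|^2\lesssim\|Du\|^2+\|h\|\mathsf N+o(1)\mathsf N^2. \tag{16}$$

We have $pv_1=0$ and $\|D_V\iota h\|\lesssim\varepsilon^{1/2}\|h\|$. Lemma 4(c) is scale invariant, so

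$$\|\nabla_Vv_1\|\lesssim\|D_Vu_1\|+\|h\|.$$

The horizontal Weitzenböck formula reads $D_H^2=\nabla_H^*\nabla_H+O(1)+O(r)\nabla_V$. With (15) it gives

$$\|\nabla_Hu_1\|\lesssim\|D_Hu_1\|+\|h\|+o(1)\mathsf N.$$

Differentiating $h=pu_1$ gives $\|h\|_{H^1}\lesssim\|\nabla_Hu_1\|+\|u_1\|$. Then $\|\nabla_Hv_1\|\lesssim\|\nabla_Hu_1\|+\|h\|_{H^1}$. Together with (14) and (16), these bounds yield

$$\mathsf N^2\lesssim\|Du\|^2+\|h\|\mathsf N+o(1)\mathsf N^2.$$

This proves the case $j=0$.

*Higher derivatives.* For $|I|=j\ge1$, put $u^I=\nabla^Iv+\iota\nabla^Ih$. By (10) and (12),

$$\|Du^I\|\lesssim\|Du\|_j+\mathsf N_{j-1}(u).$$

Put $g=p\nabla^Iv$. Differentiating $pv=0$ expresses $g$ through at most $j-1$ horizontal derivatives of $v$ on $r\lesssim\varepsilon$. By (9), $\varepsilon^{-1}\|g\|+\|g\|_{H^1}\lesssim[v]_{j-1}$, and so $[\iota g]_0\lesssim[v]_{j-1}$.

The decomposition of $u^I$ is $(\nabla^Iv-\iota g)+\iota(\nabla^Ih+g)$. Applying the case $j=0$ to $u^I$ gives $\mathsf N_j(u)\lesssim\|Du\|_j+\mathsf N_{j-1}(u)$. Induction finishes the proof. ∎

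### 5.3 Inversion

Let $\Pi$ be the $L^2(N)$ projection onto $\mathcal K$.

**Proposition 8.** *For each $j$ and all small $\varepsilon$, the map*

$$\mathcal X_j\oplus\mathcal K\to\mathcal Y_j\oplus\mathcal K,\qquad(u,c)\mapsto(f,c')=(Du+\iota c,\ \Pi\iota^*u)$$

*is an isomorphism. When $c'=0$,*

$$\mathsf N_j(u)+\varepsilon^{-1/2}\|h\|_{H^j}\lesssim\|f\|_j+\varepsilon^{-1/2}\|\iota^*f\|_{H^j}. \tag{17}$$

*Proof.* Apply $\iota^*$ to the first equation. By (12) and (13),

$$\|\mathcal Fh+c-\iota^*f\|_{H^{j-1}}+|\Pi h-c'|\lesssim\varepsilon^{1/2}(\mathsf N_j(u)+|c|).$$

The map $(h,c)\mapsto(\mathcal Fh+c,\Pi h)$ is an isomorphism $H^j\oplus\mathcal K\to H^{j-1}\oplus\mathcal K$. Hence

$$\|h\|_{H^j}+|c|\lesssim\|\iota^*f\|_{H^j}+|c'|+\varepsilon^{1/2}\mathsf N_j(u).$$

Proposition 7 gives $\mathsf N_j(u)\lesssim\|f\|_j+|c|+\|h\|$. Absorbing, we get $\mathsf N_j(u)+|c|\lesssim\|f\|_j+|c'|$, and then (17). So the map is injective with closed range.

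Let $j=0$, and let $(g,c'')\in L^2\oplus\mathcal K$ be orthogonal to the range. Then $Dg+\iota c''=0$ and $\Pi\iota^*g=0$. For fixed $\varepsilon$ the curvature is bounded. So $g,Dg\in L^2$ imply $g\in\mathcal X_0$, by the Weitzenböck formula with cutoffs. Injectivity gives $(g,c'')=0$, so the map is onto.

For $f\in C^\infty_c$, apply the same Weitzenböck argument successively to the derivatives $\nabla^Iu$ of the solution. It shows that $u\in\mathcal X_j$. Thus the range is dense for every $j$. ∎

This isomorphism is $G$-equivariant. If $f\in S^+$ and $c'=0$, then $u\in S^-$ and $c\in\mathcal K^+$.

## 6. Proof of Theorem A

**Lemma 9.** $\|[u\wedge u']\|_8\lesssim\varepsilon^{1/2}[u]_8[u']_8$.

*Proof.* By the Leibniz rule, it suffices to estimate $[a,a']$ for $a=\nabla^Iu$ and $a'=\nabla^Ju'$ with $|I|+|J|\le8$. All covariant Sobolev constants below are uniform, by Kato's inequality.

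Let $B_q\subset\nu_q$ be the ball of radius $2\delta$, and put $|a|_q=\|\nabla a\|_{L^2(B_q)}+\|a/\rho\|_{L^2(B_q)}$. Then $\|a\|_{L^6(B_q)}\lesssim|a|_q$. Let $\tilde a$ equal $a^\perp$ on $r\ge R_1\varepsilon$ and $a$ elsewhere. By (3), $\|\tilde a\|_{L^2(B_q)}\lesssim\varepsilon|a|_q$, so $\|\tilde a\|_{L^3(B_q)}\lesssim\varepsilon^{1/2}|a|_q$. By (3) and Hölder's inequality,

$$\|[a,a']\|_{L^2(B_q)}\lesssim\varepsilon^{1/2}|a|_q|a'|_q.$$

We may assume $|I|\le4$. Sobolev embedding on $N$ and (10) give $\sup_q|a|_q\lesssim[u]_8$. Taking the $L^2$ norm in $q$ proves the estimate on the tube.

On $r\ge2\delta$, (3) gives $|[a,a']|\lesssim\varepsilon(|\nabla a||a'|+|a||\nabla a'|)$. The two terms are symmetric, so consider the first, for arbitrary $I,J$. Four derivatives in $L^2$ control the supremum on small balls. If $|J|\le4$, bound $a'$ in $L^\infty$, using (9), and $\nabla a$ in $L^2$. Otherwise $|I|\le3$, and we bound $\nabla a$ in $L^\infty$ and $a'$ in $L^2$. ∎

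**Step 1: contraction.** Put

$$\|u\|_X=\mathsf N_8(u)+\varepsilon^{-1/2}\|h\|_{H^8},\qquad\|f\|_Y=\|f\|_8+\varepsilon^{-1/2}\|\iota^*f\|_{H^8}.$$

By (17), the solution operator $f\mapsto u$ is uniformly bounded from $Y$ to $X$. Lemma 6, (11) and $\int_{|y|<\delta}\rho^{-3}dy\lesssim|\log\varepsilon|$ give

$$\|e\|_Y\lesssim\varepsilon^{3/4}|\log\varepsilon|.$$

By (12), $[u]_8+[\iota h]_8\lesssim\varepsilon^{-1/2}\|u\|_X$. Lemma 9 then gives $\|Q(u,u')\|_8\lesssim\varepsilon^{-1/2}\|u\|_X\|u'\|_X$.

The 1-forms $\iota h$ and $\iota h'$ lie in the radial parallel transport of $V$. So $\Gamma=1$ on $Q(\iota h,\iota h')$, and

$$\iota^*Q(\iota h,\iota h')=0.$$

Every other term of $Q(u,u')$ contains $v$ or $v'$. Hence $\|\iota^*Q(u,u')\|_{H^8}\lesssim\|u\|_X\|u'\|_X$, and altogether

$$\|Q(u,u')\|_Y\lesssim\varepsilon^{-1/2}\|u\|_X\|u'\|_X.$$

Since $\varepsilon^{-1/2}\|e\|_Y\to0$, the contraction principle gives a $G$-invariant $u\in\mathcal X_8$ and $c\in(\mathcal K^+)^G$ with

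$$e+Du+Q(u,u)+\iota c=0,\qquad[u]_8\lesssim\varepsilon^{1/4}|\log\varepsilon|. \tag{18}$$

As $\Gamma=-1$ on $\iota c$, this field is orthogonal to $\eta$. So (2) gives

$$F_{\mathbf A+u}\cdot\eta=-\iota c. \tag{19}$$

**Step 2: smoothness.** The proof of Lemma 9 shows that $\sup_q\|u\|_{L^6(B_q)}<\infty$, and that $u$ is bounded outside the tube. By (18), $u\in W^{1,3}_{\rm loc}$. Integrate the three-dimensional Gagliardo–Nirenberg inequality

$$\|u\|^8_{L^8(B_q)}\le C_m\|u\|^2_{W^{1,3}(B_q)}\|u\|^6_{L^6(B_q)}$$

over $q$. This gives $u\in L^8_{\rm loc}$. Since $8>n$, elliptic bootstrapping shows that $u$ is smooth.

**Step 3: $c=0$.** For $n=7$ this is the hypothesis. For $n=6$ we have $c=c_0Z_0$ with $c_0\in\mathbb R$. Consider

$$I(\mathbf A')=\int_M\langle F_{\mathbf A'}\cdot\eta,\ F_{\mathbf A'}\cdot\eta'\rangle .$$

A real 2-form satisfies $\alpha\cdot\alpha=-|\alpha|^2+\alpha\wedge\alpha$, and $\eta\perp\eta'$. So the integrand is $-\langle\eta,\langle F\wedge F\rangle\cdot\eta'\rangle$. By Chern–Weil theory, $I$ is unchanged by compactly supported perturbations. On the end, $F_{\mathbf A}\cdot\eta=0$ and $|F_{\mathbf A}\cdot\eta'|=2|d\phi|\in L^2$. By Lemma 9, $u\mapsto I(\mathbf A+u)$ is continuous on $\mathcal X_8$. Hence $I(\mathbf A+u)=I(\mathbf A)$.

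We claim that $I(\mathbf A)=0$. For $\mathbf A$,

$$\langle F\wedge F\rangle=\langle F_A\wedge F_A\rangle+2\,d\langle\Phi,F_A\rangle\wedge ds.$$

The first term contributes nothing, because its product with $\partial_t\cdot\partial_s$ is a 6-form, and 6-forms act skew-symmetrically. So the integrand is the divergence of a vector field that is linear in $\langle\Phi,F_A\rangle$, and it vanishes for $r\ge2\delta$. Thus $I(\mathbf A)$ is a flux through $\{r=3\delta\}$. There $\Phi=(m+\phi)\sigma$ and $F_A$ is independent of $m$, so $I(\mathbf A)$ is an affine function of $m$. But Lemma 6 gives $|I(\mathbf A)|\lesssim\varepsilon^{3/4}|\log\varepsilon|\to0$. This proves the claim.

By Lemmas 6 and 9 and (18), $F_{\mathbf A+u}-F^{0,2}_{\mathbf B_m}$ is bounded in $L^2(r\le\delta)$. Also $F^{0,2}_{\mathbf B_m}\cdot\eta'=\varepsilon^{-2}Z_0(q,y/\varepsilon)+O(1)$. So (19) gives

$$0=I(\mathbf A+u)=-c_0\big(\varepsilon^{-1/2}\|Z_0\|^2+O(1)\big).$$

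Therefore $c_0=0$ for small $\varepsilon$.

**Step 4: behaviour at infinity.** Fix $m$. Since $u\in\mathcal X_8$, both $u$ and $\nabla u$ tend to zero at infinity. In particular the mass is $m$. If $n=6$, the Yang–Mills equation makes $|\Psi|^2$ subharmonic. It tends to zero, so $\Psi=0$. Thus $\mathbf A+u$ solves (1).

On the end $\mathbf A$ is reducible, and (18) splits as

$$Du^\perp=-2Q(u^\parallel,u^\perp),\qquad Du^\parallel=-Q(u^\perp,u^\perp).$$

Apply $D$ to the first equation and use $|\nabla u^\perp|\ge\frac m2|u^\perp|$. Far out, $(d^*d+c_1)|u^\perp|^2\le0$ for some $c_1>0$. So $u^\perp$ and its derivatives decay exponentially, and therefore so does $\nabla^*\nabla u^\parallel$. Comparison with the Green function and interior estimates give $\nabla u^\parallel=O(r^{1-n})$. Hence $F_{A_m}=O(r^{-2})$ and $d_{A_m}\Phi_m\in L^2$.

**Step 5: convergence.** Assertions 2 and 3 follow from the definition of $\mathbf A$ and the bound $\sup_q|u|_q\lesssim[u]_8\to0$. Assertion 2 implies irreducibility for large $m$. Assertion 1 follows from (M1), because $F_{\mathbf A+u}-F^{0,2}_{\mathbf B_m}$ is bounded in $L^2(r\le\delta)$ and $d_{A_m}\Phi_m$ is bounded in $L^2(r\ge\delta)$. ∎

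## 7. Proof of Theorem B

Let $L\subset E|_{M\setminus N}$ be the orthogonal complement of the given section. After possibly changing the sign of the section, transversality gives $E\cong\pi^*\nu$ and $L\cong T$ near $N$. Lemma 2 gives a Dirac monopole with $k=1$ and $\mathcal L$ trivial. So $\beta$ is a 1-form on $N$, and a change of trivialisation replaces it by $\beta+d\vartheta$.

**A Dirac operator on $N$.** Let $\mathcal D=\sum e_i\cdot\nabla_i^0$ act on

$$\{\Gamma=-1\}=V\cdot\eta\ \oplus\ H\cdot\partial_s\cdot\eta\ \subset S|_N.$$

For a section $\alpha$ of $H$ we have $\mathcal D(\alpha\cdot\partial_s\cdot\eta)=\partial_s\cdot(d\alpha+d^*\alpha)\cdot\eta$. This vanishes exactly when $d^*\alpha=0$ and $d\alpha$ is anti-self-dual on the closed 4-manifold $N$ or $N\times S^1_t$. Equivalently, $\alpha$ is harmonic. So the positive kernel of $\mathcal D$ is zero for $n=7$, and is $\mathbb R\eta'$ for $n=6$.

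In the latter case $\beta\cdot\partial_s\cdot\eta\perp\eta'$ pointwise. So in both cases we can solve $\mathcal D((x+\vartheta\partial_s)\cdot\eta)=-\beta\cdot\partial_s\cdot\eta$ for a normal field $x$ and a function $\vartheta$. After replacing $\beta$ by $\beta+d\vartheta$, this says

$$\textstyle\sum e_i\cdot w_i\cdot\eta=0,\qquad w_i=\nabla_ix+\beta_i\partial_s\in V. \tag{20}$$

**The family.** The spherically symmetric charge-one monopole is $SO(3)$-equivariant. With the normal connection, it defines a family on $\pi^*\nu$ with $F^{1,1}=0$. Add $\Phi\beta$ to this connection, and pull back by $y\mapsto y+x(q)$. Identify the bundles at infinity by parallel transport along the segments from $y$ to $y+x$. The translation then changes the model connection by $\mathcal S^{-2}$, while $\Phi\beta=\sigma\beta+\mathcal S^{-1}$. So we obtain a monopole family for $(\mathcal L,\beta)$, with $\zeta_i=w_i\lrcorner F^{0,2}$.

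For ASD $F$ and $w\in V$, the Clifford relations give

$$(w\lrcorner F)\cdot\eta=\tfrac12F\cdot w\cdot\eta. \tag{21}$$

Thus $F^{1,1}\cdot\eta=\frac12F^{0,2}\cdot\sum e_i\cdot w_i\cdot\eta=0$ by (20), and the family is Fueter.

**Unobstructedness.** The map $\psi\mapsto F^{0,2}\cdot\psi$ injects $\{\Gamma=-1\}$ into $K$. Both have rank 8, so it is an isomorphism. We show that it intertwines $\mathcal D$ and $\mathcal F$.

We have $\nabla_iF^{0,2}=d_V\zeta_i=\nabla_{w_i}F^{0,2}$. So it suffices that

$$\int_{\mathbb R^3}\langle\nabla_w\nabla_a\Phi,\nabla_b\Phi\rangle=0\qquad(w\in V,\ 1\le a,b\le3).$$

For $w=\partial_s$, this integral is a rotation-invariant skew 2-tensor, hence zero. For $w=e_c\in\nu$, it is an invariant 3-tensor, hence a multiple of $\epsilon_{cab}$. Contract with $\epsilon_{cab}$ and use the Bogomolny equation. The result is a multiple of $\sum_b\int\langle[\nabla_b\Phi,\Phi],\nabla_b\Phi\rangle=0$.

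Therefore $\mathcal K^+$ is $0$ for $n=7$ and $\mathbb RZ_0$ for $n=6$, and Theorem A applies. The identifications used are homotopic to the original one, so the glued bundle is $E$. ∎

## 8. Proof of Theorem C

The group $SO(4)$ preserves the Stenzel structure, and $M\setminus N\cong\nu\setminus N$ equivariantly, where $N=S^3=Sp(1)$. Apply Lemma 2 equivariantly to $L=T^k$. Then $\mathcal L$ is trivial, and $\beta=0$ by invariance.

Let $\Lambda\cong O(2)\subset SO(3)$ be the stabiliser of a line. Let $G=Sp(1)\rtimes\Lambda\subset SO(4)$, where $Sp(1)$ acts by left multiplication and $\Lambda$ fixes $1\in N$. The group $\Lambda$ acts on $\nu_1=\mathbb R^3$ in the standard way and fixes no nonzero vector.

**The fibre monopole.** A degree-$k$ rational map modulo target rotations is a base-point-free 2-plane in $\operatorname{Sym}^k\mathbb C^2$, together with a Hermitian metric on it up to scale. Under the double cover of $\Lambda$, the space $\operatorname{Sym}^k\mathbb C^2$ splits into the pairwise inequivalent irreducible summands

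$$\langle z_0^jz_1^{k-j},\ z_0^{k-j}z_1^j\rangle,\qquad0\le j\le k/2.$$

The only invariant base-point-free plane is $\langle z_0^k,z_1^k\rangle$, and its invariant metric is unique up to scale. By (M3), $\Lambda$ has exactly one fixed point $\mathbf B_1$ in $\mathcal M_k/S^1$. This is the axially symmetric $k$-monopole.

An isolated fixed point of a compact group has no nonzero invariant tangent vector. By (M2), $(K_1^-)^\Lambda$ is therefore the line spanned by $d_A\Phi$. Clifford multiplication by $\partial_t$ identifies $K_1^-$ with $K_1^+$ equivariantly. Hence

$$(K_1^+)^\Lambda=\mathbb R\,F^{0,2}\cdot\eta'. \tag{22}$$

**The family.** Since $\mathbf B_1$ is irreducible, $\Lambda$ lifts uniquely to its $SO(3)$-bundle so as to preserve $\mathbf B_1$. In the radial gauge of §3, the lift acts on $T^k$ by the natural action times a character of $\Lambda$. Extend this character to $G$ through $G\to\Lambda$, and twist the action of $G$ on $L$ by it. The Dirac monopole remains invariant.

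Transport $\mathbf B_1$ to all fibres by $G$. Choose invariant horizontal components equal to those of $\mathbf B_\infty$ for large $|y|$, and pass to Coulomb gauge. This gives a $G$-invariant monopole family $\mathbf B$. Since $G$ is transitive on $N$, (22) shows that every invariant section of $K^+$ is a constant multiple of $Z_0=F^{0,2}\cdot\eta'$.

**The Fueter equation.** By (7), $F^{1,1}\cdot\eta$ is such a multiple. It remains to show that it is orthogonal to $Z_0$ on $\nu_1$.

We have $e_i\cdot\eta'=v_i\cdot\eta$ for some $v_i\in V$. In fact $v_i\in\nu_1$, because $\langle e_i\cdot\partial_t\cdot\partial_s\cdot\eta,\partial_s\cdot\eta\rangle=0$. By (21), it suffices to prove that

$$\int_{\nu_1}\langle\zeta_i,\ v\lrcorner F^{0,2}\rangle\,dy=0\qquad\text{for all }v\in\nu_1.$$

In the trivialisation given by $Sp(1)$, the vertical part of $\mathbf B$ is constant. The horizontal lift of a left-invariant field $e_i$ is $e_i+R_i$, where $R_i$ is an infinitesimal rotation of $\mathbb R^3$. Hence

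$$\zeta_i=R_i\lrcorner F^{0,2}-d_V\xi_i$$

with $\xi_i$ bounded. Pair each term with $v\lrcorner F^{0,2}$ over the ball $|y|\le R$.

For the first term, anti-self-duality gives

$$\langle R_i\lrcorner F^{0,2},v\lrcorner F^{0,2}\rangle=\tfrac12|F^{0,2}|^2\langle R_i,v\rangle.$$

Its integral vanishes, because $|F^{0,2}|^2$ is $\Lambda$-invariant, $\langle R_i,v\rangle$ is linear in $y$, and $\Lambda$ fixes no nonzero vector.

For the second term, $d_V^*(v\lrcorner F^{0,2})=0$, so only a boundary integral remains. The curvature of $T^k$ on the fibre has no radial component, so $F^{0,2}(v,y/|y|)=O(|y|^{-3})$. The boundary integral is therefore $O(R^{-1})$.

Letting $R\to\infty$ shows that $\mathbf B$ is a Fueter family. It is $G$-unobstructed by (22), so Theorem A applies. Every $SO(3)$-bundle on $T^*S^3$ is trivial, so the resulting monopoles lift to $SU(2)$. ∎
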